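\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\alph*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Invariant web bases]{Mapping class group invariant web bases for $SL_n$ skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $SL_n$ skein module of any punctured surface has a $\Z[q,q^{-1}]$-basis consisting of individual webs which is permuted, up to sign, by the mapping class group. Such bases are provided by multicurves when $n=2$ and by non-elliptic webs when $n=3$. Our construction works for all $n$, and the basis is unitriangular with respect to a canonical basis. At $q=1$, it gives an invariant basis of web functions on the $SL_n$ character variety.
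\end{abstract}

\maketitle

\section{Introduction}

Webs are planar diagrams for homomorphisms between tensor products of fundamental representations of quantum $SL_n$. The relations between them were found by Cautis, Kamnitzer and Morrison \cite{CKM}. Brundan \cite{Bru} used the $q$-Schur category to develop the calculus over $\A:=\Z[q,q^{-1}]$, with explicit bases for its morphism spaces. Since the relations are local, webs can be drawn on any oriented surface. The purpose of this article is to find a basis of webs which is respected by all of the symmetries of the surface.

Let $\Sigma$ be a {\em punctured surface}, that is, a closed connected oriented surface with a finite non-empty set of points removed. Its {\em skein module} $\Sk_n(\Sigma)$ is the free $\A$-module on isotopy classes of $SL_n$ webs in $\Sigma$, modulo all linear relations which hold in a disc. A {\em web} always means a single embedded diagram, with no crossings and no projectors. Up to extension of scalars and normalization, this is the module underlying the $SL_n$ skein algebra of \cite{Sik2,LS}.

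\begin{introtheorem}\label{th1}
For every $n\geq2$ and every punctured surface $\Sigma$, the $\A$-module $\Sk_n(\Sigma)$ has a basis consisting of webs which is permuted, up to sign, by the mapping class group of $\Sigma$.
\end{introtheorem}

For $n=2$, this is Przytycki's theorem on multicurves \cite{Prz}. For $n=3$, it is the theorem of Sikora and Westbury \cite{SWe} extending Kuperberg's non-elliptic basis \cite{Kup} to surfaces; see also \cite{FS,DS}. Both proofs use relations which simplify a diagram, and the square-switch relation for larger $n$ does not do that. The lack of a corresponding basis in higher rank is noted in \cite{LS,CHW}.

Even for a disc, where the only symmetries are rotations, the problem is substantial. The web bases of \cite{Wes1,Fon,Eli} and the codeterminants of \cite{Bru} depend on a base point. Rotation-invariant web bases were constructed for $n=4$ by Gaetz, Pechenik, Pfannerer, Striker and Swanson \cite{GPPSS} (see also \cite{EG}), and in Pl\"ucker degree two by Fraser \cite{Fra}. Dual canonical bases and theta bases are invariant in all ranks, but their elements are not given as webs.

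We prove a more precise statement. Given an ideal triangulation of $\Sigma$, a {\em lamination} is a choice of a dominant weight for each arc, and of a dual canonical basis vector in the resulting space of invariants for each triangle. The set $\Lambda(\Sigma)$ of laminations does not depend on the triangulation. It is a form of the set of glued hives considered by Goncharov and Shen \cite{GS}.

\begin{introtheorem}\label{th2}
There are two $\A$-bases for $\Sk_n(\Sigma)$, a {\em canonical basis} $\{b_\ell\:|\:\ell\in\Lambda(\Sigma)\}$ and a basis of webs $\{W_\ell\:|\:\ell\in\Lambda(\Sigma)\}$, such that $\phi(b_\ell)=\pm b_{\phi\ell}$ and $\phi(W_\ell)=\pm W_{\phi\ell}$ for every mapping class $\phi$. Moreover,
\[
W_\ell\in\pm b_\ell+\sum_{\ell'\lhd\ell}\A\, b_{\ell'}
\]
for an invariant partial order $\unlhd$ in which each lamination has finitely many predecessors.
\end{introtheorem}

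These bases specialize to any commutative ring and any invertible $q$. In particular:

\begin{introtheorem}\label{th3}
The ring $\C[\Hom(\pi_1\Sigma,SL_n)]^{SL_n}$ has a basis consisting of functions defined by webs embedded in $\Sigma$ which is permuted, up to sign, by the mapping class group.
\end{introtheorem}

A triangulation gives a basis of webs quite easily. The difficulty is that $W_\ell$ must be fixed by the stabilizer of $\ell$, which may be infinite and may contain torsion. So the decomposition of the surface used to build $W_\ell$ has to vary with $\ell$, and yet all of the webs must be triangular for one order. We cut $\Sigma$ along arcs which are shortest with respect to $\ell$. When two such arcs cross, the lamination degenerates between them, and this lets us make a canonical choice ($\S$\ref{s6}). The key point is Lemma~\ref{persist}: a shortest arc for $\ell$ stays equally short for the other relevant terms of $W_\ell$, even if we did not cut along it. The induction ends with polygons. These are treated in $\S$\ref{s3}, by attaching a positroid to each canonical basis vector.

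Several ideas are borrowed. The link between string data and tropical Pl\"ucker relations comes from \cite{BZ,Kam}; see \cite{Fri} for the Grassmannian. Bridge decompositions of positroids are standard \cite{Pos,Lam1}, and their relevance to webs is suggested by \cite{FLL,Fra}. Corner arcs are used for $n=3$ in \cite{FS,DS}. Our canonical basis is defined in the manner of \cite{FK}. The inequality in Lemma~\ref{flat}(a) is a discrete version of the positivity in \cite{MZ}. In $\S$\ref{s6}, we use the Ptolemy diagrams of \cite{HJR} and surgery on arcs as in \cite{Hat}.

We do not treat closed surfaces. Nor do we characterize the basis webs by forbidden subgraphs, or claim that they are the non-elliptic ones when $n=3$. Finally, since a web determines a vector only up to a sign coming from its tags, {\em all webs and basis vectors are considered up to sign}, and $\doteq$ denotes equality up to sign.

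\section{Webs in a disc}\label{s2}

Let $V$ be the natural $U_q\mathfrak{sl}_n$-module over $\A$. The exterior power $\ext^tV$ has basis $v_S$ for the $t$-element subsets $S\subseteq\{1,\dots,n\}$. Let $\inv(S,T):=\#\{(s,t)\in S\times T\:|\:s>t\}$. As in \cite[Th.~4]{Bru}, the merge and split of strings of thickness $a$ and $b$ are
\begin{equation}\label{ms}
v_S\otimes v_T\mapsto\delta_{S\cap T,\varnothing}(-q)^{\inv(S,T)}v_{S\cup T},\qquad
v_U\mapsto q^{-ab}\!\!\sum_{U=S\sqcup T,\ |S|=a}\!\!(-q)^{\inv(S,T)}v_S\otimes v_T.
\end{equation}
Strings of thickness $0$ or $n$ are called {\em trivial}. They carry the trivial module, and we erase them. This produces cups and caps, and makes a string of thickness $t$ equivalent to a reversed string of thickness $n-t$. The resulting pivotal category is an $\A$-form of the spider of \cite{CKM}.

For $\lambda\in\{0,\dots,n\}^m$, let $M(\lambda)$ be the module of invariants in $\ext^{\lambda_1}V\otimes\cdots\otimes\ext^{\lambda_m}V$. It is spanned by the webs in a disc with boundary $\lambda$. Fix $m$ and $k$, and let $M:=\bigoplus_{|\lambda|=nk}M(\lambda)$. Let $F_i^{(c)}$ add a rung carrying thickness $c$ from the $i$th string to the next one, and let $E_i^{(c)}$ add the opposite rung. By skew Howe duality (\cite{CKM}, and \cite[Th.~4.7, $\S$8]{Bru} over $\A$), these operators make $M$ into the Weyl module for $U_q\mathfrak{gl}_m$ of highest weight $(n^k,0^{m-k})$. Let $B$ be its canonical basis. Every web is, up to sign, a product of rungs applied to the highest weight vector. Hence, the bar involution fixes every web.

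Rotating a web by one boundary point defines the map
\[
R:x\otimes v_S\mapsto q^{\sum_{s\in S}(2s-n-1)}v_S\otimes x.
\]
We also allow rungs between the last string and the first. Then $E_i,F_i$ are defined for all $i\in\Z/m$, and conjugation by $R$ increases $i$ by one. The following is known; see \cite[28.2.9]{Lus} and \cite{Rho,Lam2}.

\begin{lemma}\label{rot}
The rotation $R$ permutes $B$ up to sign.
\end{lemma}

\begin{proof}
The summands of $M$ on which $\lambda_m$ is constant are Weyl modules for $U_q\mathfrak{gl}_{m-1}$, and $B$ is the union of their canonical bases. The same holds for $\lambda_1$. The map $R$ takes the first family of summands isomorphically to the second. It commutes with the bar involution, so it matches their highest weight vectors up to sign.
\end{proof}

Thus, $B$ has crystal operators $\te_i,\tf_i$ and functions $\eps_i,\varphi_i$ for all $i\in\Z/m$. A statement involving a proper subset of the indices can be rotated into a statement about $U_q\mathfrak{gl}_m$. By \cite[$\S$5]{Kas1},
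\[
F_i^{(c)}b\in\pm{\textstyle\genfrac{[}{]}{0pt}{}{\eps_i(b)+c}{c}}\tf_i^cb+\sum_{\eps_i(b')>\eps_i(b)+c}\A\, b',
\]
and similarly for $E_i^{(c)}$. This implies the first part of the next lemma. The second part is Kashiwara's argument for Demazure modules \cite{Kas2}.

\begin{lemma}\label{sl2}
\begin{enumerate}
\item If $\eps_i(b)<c$ then $b$ does not occur in $F_i^{(c)}x$ for any $x\in M$. If $\eps_i(b)=c$ then its coefficient is, up to sign, the coefficient of $\te_i^cb$ in $x$.
\item Let $N$ be an $E$-stable subspace of a finite-dimensional based $U_q\mathfrak{sl}_2$-module over $\Q(q)$ which is spanned by basis vectors. Then $\sum_cF^{(c)}N$ is spanned by the basis vectors $b$ with $\te^{\max}b\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), take a basis vector $b\in N$ of maximal weight. Then $Eb=0$. So the non-zero vectors $F^{(c)}b$ are integral, bar-invariant, and congruent to $\tf^cb$ in the crystal lattice. Hence, they are basis vectors. Now factor out the based submodule that they span, and use induction on dimension.
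\end{proof}

\section{Positroids and rotation}\label{s3}

In this section, we prove the result needed to start the induction.

\begin{theorem}\label{disc}
There are webs $W_b\ (b\in B)$ such that $RW_b\doteq W_{Rb}$, and whose transition matrix to $B$ is triangular with diagonal entries $\pm1$ for some ordering of $B$.
\end{theorem}

We assume that $m\geq3$ and $0<k<m$, since otherwise each $b$ is itself a web. Consider the bijections $f:\Z\to\Z$ with $f(i+m)=f(i)+m$ and $\sum_{i=1}^m(f(i)-i)=km$. They form the coset $f_0\widetilde S_m$ of the affine symmetric group, where $f_0(i):=i+k$. This defines their reduced words and the Bruhat order. For a reduced expression $f=f_0s_{i_1}\cdots s_{i_l}$, let
\[
b\cdot f:=\te_{i_l}^{\max}\cdots\te_{i_1}^{\max}b.
\]
The exponents $(c_1,\dots,c_l)$ used here are the {\em string data} of $b$. Let $t_j(b,f)$ be the sum of the $c_r$ with $i_r\equiv j$, and $t(b,f):=c_1+\cdots+c_l$. The operators $\te_i^{\max}$ satisfy the braid relations. The string data for $(i,i+1,i)$ and $(i+1,i,i+1)$ are related by
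\begin{equation}\label{a2}
(c_1',c_2',c_3')=\big(\max(c_3,c_2-c_1),\ c_1+c_3,\ \min(c_1,c_2-c_3)\big);
\end{equation}
see \cite{BZ,Lit}. So $b\cdot f$ and $t_j(b,f)$ do not depend on the reduced expression.

\begin{lemma}\label{mono}
If $b$ occurs in $F_{i_1}^{(a_1)}\cdots F_{i_l}^{(a_l)}x$ for some $x\in M$ then $t(b,f)\geq a_1+\cdots+a_l$.
\end{lemma}

\begin{proof}
Let $E_i$ and $F_i$ act on $\Q(q)[z,z^{-1}]\otimes M$ as $zE_i$ and $z^{-1}F_i$. For each $i$, this is a direct sum of finite-dimensional based $U_q\mathfrak{sl}_2$-modules. Let $N_l$ be the span of the $z^db$ with $d\geq0$, and $N_{r-1}:=\sum_cF_{i_r}^{(c)}N_r$. By the commutation relations, every $N_r$ is stable under all of the $E_i$. Applying Lemma~\ref{sl2}(b) repeatedly, $N_0$ is spanned by the $z^db$ with $d+t(b,f)\geq0$. The lemma follows.
\end{proof}

We say that $f$ is {\em bounded} if $i\leq f(i)\leq i+m$ for all $i$. Then $f(\Z_{\leq j})=\Z_{\leq j}\sqcup I_j(f)$ for a $k$-element subset $I_j(f)$ of $(j,j+m]$. A {\em positroid} is the set of positions of the non-zero maximal minors in a real $k\times m$ matrix of rank $k$ whose maximal minors are non-negative. We need two known facts.
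\begin{itemize}
\item Positroids are parametrized by the bounded $g$. For bounded $f$, the positroid of $g$ contains every $I_j(f)$ modulo $m$ if and only if $f\geq g$ \cite{Pos,KLS,Oh}.
\item Suppose that a real function $p$ on $k$-element subsets of $\Z/m$ satisfies
\begin{equation}\label{pl}
p(Sxz)+p(Syw)=\max\big(p(Sxy)+p(Szw),\ p(Sxw)+p(Syz)\big)
\end{equation}
for all cyclically ordered $x,y,z,w\notin S$. Then the subsets which maximize $p$ form a positroid \cite{SW,LPW}.
\end{itemize}

For $b\in B$ of weight $\lambda$, let $h_j(b,f):=\lambda_1+\cdots+\lambda_j+t_j(b,f)$, extended to $j\in\Z$ so that $h_{j+m}=h_j+nk$. The $j$th part of the weight of $b\cdot f$ is $h_j(b,f)-h_{j-1}(b,f)$.

\begin{lemma}\label{plucker}
For each $b\in B$, there is a function $p_b$ satisfying \eqref{pl} such that
\[
h_j(b,f)=p_b(I_j(f))+\frac nm\sum_{x\in I_j(f)}x
\]
for all $j$ and all bounded $f$.
\end{lemma}

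\begin{proof}
The number $h_j(b,f)$ is unchanged when $f$ is replaced by $fs_i$ for $i\not\equiv j$. So it depends only on the set $f(\Z_{\leq j})$. For $J\subseteq(j,j+m]$, let $D_j(J)$ be the number attached in this way to $\Z_{\leq j}\cup J$. It can be computed from any $f$ which permutes the values of $f_0$ in $(j,j+m]$ so that those in $J$ come first. After a rotation, these values occupy the positions $1,\dots,m$. We claim for $|J|=k$ that
\begin{equation}\label{ends}
\begin{aligned}
D_j(J\cup\{j+1\})&=D_j(J)&&\text{if }j+1\notin J,\\
D_j(J\setminus\{j+m\})&=D_j(J)-n&&\text{if }j+m\in J.
\end{aligned}
\end{equation}
For the first of these, put $j+1$ in position $k+1$. The difference of the two sides is the $(k+1)$th part of $\wt(b\cdot f)$. A reduced word for $f$ ends with $s_1\cdots s_k$. So a highest weight element for $\mathfrak{gl}_{k+1}$ can be reached from $b\cdot f$ using only $\te_1,\dots,\te_{k-1}$. Its $(k+1)$th part is $0$ by the branching rule for $(n^k)$. For the second, put $j+m$ in position $k$. A reduced word now ends with $s_{m-1}\cdots s_k$. So the $k$th part of $\wt(b\cdot f)$ is the first part of a highest weight for $\mathfrak{gl}_{m-k+1}$, which is $n$.

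By \eqref{ends}, the number $D_j(J)-\frac nm\sum_{x\in J}x$ depends only on $J$ modulo $m$, and not on $j$. This defines $p_b$.

To prove \eqref{pl}, take $w=j+m$, and take $f$ whose values begin with $S$ followed by $x<y<z$. Apply \eqref{a2} to $b\cdot f$ with $i=k-1$. Writing $D$ for $D_j$, we have
\begin{align*}
D(Sy)&=D(Sx)+c_1,&D(Syz)&=D(Sxy)+c_2,\\
D(Sz)&=D(Sx)+c_1+c_3,&D(Sxz)&=D(Sxy)+c_1'.
\end{align*}
So $D(Sxz)+D(Sy)=\max(D(Sxy)+D(Sz),D(Sx)+D(Syz))$. Now insert $w$ into the three smaller sets using \eqref{ends}.
\end{proof}

Define
\[
\sigma(b,f):=t(b,f)-\frac n{2m}\sum_{i=1}^m(f(i)-i)^2.
\]
Let $\sigma(b)$ be its maximum over bounded $f$, and $\Omega(b)$ be the set of bounded $f$ attaining it.

\begin{lemma}\label{centre}
There is a bounded $f_b$ such that $\Omega(b)=\{f\text{ bounded}\:|\:f\geq f_b\}$. For $f\in\Omega(b)$, the $j$th part of $\wt(b\cdot f)$ is $\frac nm(f(j)-j)$.
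\end{lemma}

\begin{proof}
We have $\sum_{j=1}^m\sum_{x\in I_j(f)}(x-j)=\sum_{i=1}^m\binom{f(i)-i+1}{2}$. So Lemma~\ref{plucker} shows that $\sigma(b,f)-\sum_{j=1}^mp_b(I_j(f))$ does not depend on $f$. Let $f_b$ correspond to the positroid on which $p_b$ is maximal. All of the $p_b(I_j(f))$ are maximal precisely when $f\geq f_b$. This proves the first statement, and the second follows from Lemma~\ref{plucker}.
\end{proof}

Let $f^R(i):=f(i-1)+1$, so that $R(b\cdot f)\doteq(Rb)\cdot f^R$ and $f_{Rb}=f_b^R$.

\begin{lemma}\label{core}
If $f\in\Omega(b)$ then $b\cdot f$ depends only on $f$. For each such $f$, there is a web $Z_f$ in which this basis vector has coefficient $\pm1$, such that $RZ_f\doteq Z_{f^R}$.
\end{lemma}

\begin{proof}
We use downward induction on $f$. Call $i$ {\em trivial} if $f(i)\in\{i,i+m\}$, that is, if the $i$th string of $b\cdot f$ is trivial. If all positions are trivial, we take $Z_f$ to be the empty web.

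Otherwise, there is a {\em bridge}, meaning a pair of consecutive non-trivial positions $i<j$ with $f(i)<f(j)$. Exchanging these two values gives a bounded $f'>f$, so $f'\in\Omega(b)$. Let $F_{ij}^{(c)}$ be the rung from $i$ to $j$ with the trivial strings between them erased. Set
\begin{equation}\label{zf}
Z_f:=F_{ij}^{(c)}Z_{f'},\qquad c:=\tfrac nm(f(j)-f(i)).
\end{equation}

Let $u$ be the shortest permutation of $[i,j]$ which moves the strings of thickness $n$ in $b\cdot f$ to the left end and those of thickness $0$ to the right end. Lengths add in the products $fu$ and $f'u$, and $f'u=fus_r>fu$ for some $r$. Each step of a reduced word for $u$ changes two adjacent thicknesses by $(t,n)\mapsto(n,t)$ or $(0,t)\mapsto(t,0)$. The divided power of $E$ that does this is the flip up to sign, by \eqref{ms}. It also acts as $\te^{\max}$ on $B$, since it is applied to lowest weight vectors.

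These steps therefore identify $F_{ij}^{(c)}$ with $F_r^{(c)}$, and the pair $b\cdot f,\ b\cdot f'$ with the pair $b\cdot fu,\ \te_r^{\max}(b\cdot fu)$. The exponent here is $c$ by Lemma~\ref{centre}. So $b\cdot f$ is determined by $f$, and its coefficient in $Z_f$ is $\pm1$ by Lemma~\ref{sl2}(a). We check in the appendix that \eqref{zf} does not depend on the bridge. This gives the statement about $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disc}]
We first choose reduced words compatibly with rotation. The left descent set $J$ of $1\neq w\in\widetilde S_m$ is a proper subset of $\Z/m$, and $w=w_Jw'$ with lengths adding, where $w_J$ is the longest element of the parabolic subgroup. For each maximal interval $[i,j]$ of $J$, use the word $(s_i)(s_{i+1}s_i)\cdots(s_j\cdots s_i)$. Then continue with $w'$. The result is well defined up to exchanging commuting generators.

Let $(i_1,\dots,i_l)$ be this word for $f_b$, and $(c_1,\dots,c_l)$ be the string data of $b$. Define
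\[
W_b:=F_{i_1}^{(c_1)}\cdots F_{i_l}^{(c_l)}Z_{f_b}.
\]
Clearly, $RW_b\doteq W_{Rb}$. By Lemmas~\ref{sl2}(a) and \ref{core}, the coefficient of $b$ is $\pm1$.

Suppose that $b'$ occurs in $W_b$. By Lemma~\ref{mono}, $\sigma(b')\geq\sigma(b',f_b)\geq\sigma(b)$. If $\sigma(b')=\sigma(b)$ then $f_b\in\Omega(b')$, so $f_{b'}\leq f_b$. If also $f_{b'}=f_b$ then the string data of $b'$ is lexicographically at least that of $b$, by Lemma~\ref{sl2}(a). If these too are equal then $b'=b$, because $b'\cdot f_b=b\cdot f_b$. This proves triangularity.
\end{proof}

\section{Polygons}\label{s4}

From now on, weights are weights of $\mathfrak{sl}_n$. We write $\nu^*:=-w_0\nu$ and $|\nu|:=\langle\nu,2\rho^\vee\rangle$. Two orders will be used: $\leq$ is the dominance order, and $\nu\preceq\nu'$ means that $\nu'-\nu$ is dominant.

A {\em word} is a sequence of thicknesses $(t_1,\dots,t_r)$ in $\{1,\dots,n-1\}$. Its weight is $\sum\omega_{t_i}$. The {\em standard word} of a dominant weight $\nu$ is the weakly decreasing one. Its dual is the standard word of $\nu^*$. Modulo morphisms which factor through words of smaller weight, two words of the same weight are isomorphic by a web that is unique up to sign; these are the neutral ladders of \cite{Eli}. For every word, we fix one such {\em sorting web} from it to the standard word.

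A {\em marked surface} $\Sigma$ is a compact connected oriented surface with a finite non-empty set of {\em vertices}, including at least one on each boundary circle. Interior vertices are {\em punctures}, and are removed. The boundary is divided into {\em sides}. An unpunctured disc is a {\em polygon}. We require polygons to have at least three vertices, and we exclude the once-punctured sphere.

Let $\mu$ assign a dominant weight to each side. The module $\Sk(\Sigma,\mu)$ is generated by the webs which meet each side in its standard word. We impose the local relations, and also set to zero any web which meets an arc parallel to a side in a word of smaller weight. This module has a bar involution fixing all webs.

The quantum integers are invertible in $\Z((q))$, so the $q$-Schur algebras over this ring are products of matrix algebras. Hence, the web category is split semisimple over $\Z((q))$. The projector from a standard word onto its top summand is called a {\em clasp}.

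For a polygon, $\Sk(\Sigma,\mu)$ is the module of invariants in the tensor product of the dual Weyl modules of highest weights $\mu$. This follows from the exactness of invariants on modules with a good filtration; see \cite{AST,Eli}. The next theorem collects standard results about it. We use Kashiwara's convention for tensor products of the crystals $B(\nu)$, and we regard $\eps(\pi)$ and $\varphi(\pi)$ as dominant weights.

\begin{theorem}\label{lusztig}
Let $\Sigma$ be a polygon.
\begin{enumerate}
\item The non-zero images of the elements of $B$ form a basis for $\Sk(\Sigma,\mu)$.
\item For a basis vector $b$ and a diagonal from $x$ to $y$, there is a dominant weight $\nu=d(x,y)$ such that $b$ is a sum of isotypic components carrying weights $\leq\nu$ across the diagonal. The component of weight $\nu$ is obtained by gluing basis vectors $b',b''$ of the two smaller polygons with a clasp. It is congruent to $b$ modulo the $q\Z[[q]]$-span of the basis. The map $b\mapsto(\nu,b',b'')$ is a bijection.
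\item List the vertices in cyclic order as $x,y_1,\dots,y_s$, and write $d$ also for the weights of the sides. The basis is parametrized by the highest weight elements
\[
u\otimes\pi_1\otimes\cdots\otimes\pi_{s-1}\otimes u'\in B(d(x,y_1))\otimes B(d(y_1,y_2))\otimes\cdots\otimes B(d(y_s,x))
\]
of weight zero. The factor $\pi_j=\pi(x;y_j,y_{j+1})$ has weight $d(x,y_{j+1})-d(x,y_j)$, and it depends only on the basis vector induced on the triangle $xy_jy_{j+1}$. To move the base vertex from $x$ to $y_1$, one deletes $u$, raises the rest to a highest weight element, and appends a lowest weight element.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite{Mac}, $B\cap M(\lambda)$ is the dual canonical basis of $M(\lambda)$, up to signs and an overall power of $q$. So (a) is dual to the fact that a tensor product of Weyl modules is a based submodule of the corresponding tensor product of fundamental modules \cite[Ch.~27]{Lus}.

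For (b), filter the product of the tensor factors on one side of the diagonal by isotypic components. This is a filtration by based submodules whose sections are direct sums of simple based modules, and it remains based on tensoring with the other factors \cite[27.1.7, 27.1.8, $\S$27.3]{Lus}. Taking coinvariants and dualizing gives the bijection, together with the parametrization in (c). Bar invariance rules out extra powers of $q$. The congruence holds because crystal lattices are compatible with isotypic decompositions. The last sentence of (c) is \cite[28.2.9]{Lus}; see also \cite{Wes2}.
\end{proof}

Using (b), a basis vector can be {\em restricted} to any subset of at least three vertices. Restriction is transitive, since gluing is associative. We have $d(y,x)=d(x,y)^*$ and $d(x,z)\leq d(x,y)+d(y,z)$. A side of weight zero can be inserted or collapsed without affecting the basis.

Let $x$ be a boundary vertex of a marked surface, and $\nu$ be dominant. To {\em add corner arcs $\nu$ at $x$}, we draw parallel strings around $x$ which cross arcs leaving $x$ in the standard word of $\nu$, and then sort the words on the adjacent sides. In the skein module, adding $\nu$ and then $\nu'$ is the same as adding $\nu+\nu'$, up to sign. For a basis vector on a triangle $xyz$ with $\pi=\pi(x;y,z)$, define the {\em corner weight}
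\[
c(x;y,z):=d(x,y)-\eps(\pi)=d(x,z)-\varphi(\pi).
\]
We allow $y$ and $z$ to be written in either order in this notation.

\begin{lemma}\label{corner}
\begin{enumerate}
\item Adding corner arcs to a polygon defines an injective map on bases. It commutes with restriction, and it has no effect on restrictions which omit the corner.
\item Corner arcs $\nu$ can be removed from a triangle at $x$ if and only if $\nu\preceq c(x;y,z)$. Adding corner arcs at $y$ or $z$ does not change $c(x;y,z)$.
\item For cyclically ordered $x,y,z,w$, the weight $c(x;y,w)$ is the infimum of $c(x;y,z)$ and $c(x;z,w)$ for the order $\preceq$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a triangle. An invariant is determined by its component which is of highest weight in the first factor and of lowest weight in the last. For a basis vector, this component is the dual canonical basis vector of the middle factor labelled by $\pi$, up to a unit. Corner arcs at $x$ leave it unchanged. Corner arcs at $z$ or $y$ multiply it by a highest or lowest weight vector, respectively. So they act on $\pi$ by the usual embedding of $B(\lambda)$ into $B(\lambda+\nu^*)$ preserving $\eps$, or into $B(\lambda+\nu)$ preserving $\varphi$. This proves (b), and (a) for triangles.

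In general, subdivide the two sides at $x$ so that the new strings end on sides of their own. The diagonal which cuts off these strings has weight zero. So a basis vector gives a basis vector of the subdivided polygon, by Theorem~\ref{lusztig}(b). Sorting a subdivided side amounts to taking the top component along the diagonal parallel to it. So it sends basis vectors to basis vectors or zero. Cutting into triangles and taking leading terms shows that the result is non-zero, and that it is obtained by adding $\nu$ to each triangle at $x$. This proves (a). Part (c) follows by comparing the two triangulations of $xyzw$.
\end{proof}

For cyclically ordered vertices $x<x'<y<z$, let
\[
\Delta(x,x';y,z):=d(x,y)+d(x',z)-d(x,z)-d(x',y).
\]
This is additive when either interval $[x,x']$ or $[y,z]$ is subdivided. We say that the two intervals are {\em unlinked} if it is zero. This is a symmetric relation.

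\begin{lemma}\label{flat}
\begin{enumerate}
\item We have $\Delta(x,x';y,z)\geq0$. So subintervals of unlinked intervals are unlinked.
\item Suppose that $[x,x']$ and $[y,z]$ are unlinked, and $y_1,\dots,y_s\in[y,z]$. The restrictions to $xy_1\cdots y_s$ and $x'y_1\cdots y_s$ differ only in their corner arcs at the first vertex. The difference of the corner weights there is $d(x',y)-d(x,y)$.
\item Each of the following is equivalent to $[x,x']$ and $[y,z]$ being unlinked:
\[
d(x,y)\preceq c(x;y,z)+c(y;x,x')^*,\qquad d(x',z)\preceq c(x';y,z)+c(z;x,x')^*.
\]
\item If a polygon has at least four vertices, and all disjoint intervals are unlinked for a basis vector $b$, then $b$ consists of corner arcs only.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta:=\pi(x;x',y)$, $\pi:=\pi(x;y,z)$ and $\pi':=\pi(x';y,z)$. By Theorem~\ref{lusztig}(c), $\pi'$ is the second factor of the highest weight element in the component of $\beta\otimes\pi$. So $\Delta=\wt\pi'-\wt\pi\geq0$, with equality if and only if $\pi'=\pi$. This proves (a) and (b).

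By the tensor product rule, $\pi'=\pi$ if and only if $\eps(\pi)\preceq\varphi(\beta')$ for every $\beta'$ obtained from $\beta$ by raising operators. For $\beta\in B(\lambda)$, the condition that $\nu\preceq\varphi(\beta')$ for all such $\beta'$ says exactly that $\beta$ is in the image of $B(\lambda-\nu)$, as one sees by descending from the highest weight element. By the proof of Lemma~\ref{corner}, this means that $\nu\preceq c(y;x,x')^*$. Since $\eps(\pi)=d(x,y)-c(x;y,z)$, we get the first criterion in (c). The second is proved in the same way, by lowering $\pi'\otimes\pi(x';z,x)$.

In (d), part (b) shows that $c(x;y,z)$ depends only on $x$. Remove all corner arcs. By (c), the diagonals of every quadrilateral now have weight zero. In a triangle with $d(y,z)=0$, we have $d(x,y)=c(x;y,z)$. So all weights are zero.
\end{proof}

\section{The canonical basis}\label{s5}

Let $\Sigma$ be a marked surface other than the twice-punctured sphere. Give it a complete hyperbolic structure of finite area with geodesic sides and ideal vertices. Let $\Gamma$ be its fundamental group, and $X$ be the cyclically ordered set of ideal vertices of its universal cover.

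A {\em lamination} $\ell$ assigns a basis vector to each polygon with vertices in $X$, compatibly with restriction and with the action of $\Gamma$. Every finite subset of $X$ lies in a finite union of triangles of a lifted triangulation. So, by Theorem~\ref{lusztig}(b), a lamination is the same as a choice of basis vectors with matching weights on the triangles of any one ideal triangulation. Self-folded triangles are allowed. On the twice-punctured sphere, a lamination is just a dominant weight, attached to the arc joining the punctures. This arc plays the role of a triangulation.

A lamination restricts to each component $Y$ of the surface obtained by cutting along a system of disjoint arcs. Corner arcs are added to a lamination at a boundary vertex $x$ by adding them at all lifts of $x$. Let $c_\ell(x):=c(x;x^+,x^-)$, where $x^\pm$ are the adjacent vertices along the boundary of the cover. We call $\ell$ {\em reduced} if all $c_\ell(x)$ are zero. By Lemma~\ref{corner}, every $\ell$ is obtained from a unique reduced lamination by adding the corner arcs $c_\ell$.

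\begin{theorem}\label{canonical}
The module $\Sk(\Sigma,\mu)$ has an $\A$-basis $\{b_\ell\}$ indexed by the laminations with side weights $\mu$. It is natural up to sign under orientation-preserving homeomorphisms, and it has the following properties.
\begin{enumerate}
\item Let $T$ be a system of disjoint arcs, and $\nu$ assign a weight to each of them. The span $\Sk_{\leq\nu}$ of the webs which cross $T$ in words of weights $\leq\nu$ is spanned by the $b_\ell$ whose weights on $T$ are $\leq\nu$. Gluing identifies $\Sk_{\leq\nu}/\Sk_{<\nu}$ with the tensor product of the skein modules of the components $Y$ of $\Sigma\setminus T$, and $b_\ell$ with $\bigotimes_Yb_{\ell|Y}$.
\item Collapsing a side of weight zero respects the bases. So does replacing a boundary circle of weight zero by a puncture.
\item Adding corner arcs to $b_\ell$ gives the basis vector of the lamination obtained by adding them to $\ell$.
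\end{enumerate}
\end{theorem}

\begin{proof}
Fix a triangulation $\tau$. Let $w_\ell$ be obtained by gluing the elements of $B$ which represent $\ell$ on the triangles. It is bar-invariant. Any web is a linear combination of those $w_\ell$ whose weights are at most the weights of the words in which it crosses $\tau$. Indeed, modulo webs with smaller weights, we can sort these words and then apply Theorem~\ref{lusztig}(a) in each triangle.

Let $s_\ell$ be obtained from $w_\ell$ by inserting a clasp on every arc. Gluing along an arc is a coend over the web category, which over $\Z((q))$ is a direct sum over its simple objects \cite{Wal,Kir}. So the $s_\ell$ are a basis over $\Z((q))$. Since $w_\ell$ is $s_\ell$ plus terms with smaller weights, the $w_\ell$ are an $\A$-basis.

Let $\mathcal L$ be the $\Z[[q]]$-span of the $s_\ell$. Every element of $\Z((q))$ is congruent modulo $q\Z[[q]]$ to a unique bar-invariant Laurent polynomial. Subtracting such multiples of lower terms from $w_\ell$, we obtain a bar-invariant $b_\ell\in\Sk(\Sigma,\mu)$ with $b_\ell\equiv s_\ell\pmod{q\mathcal L}$. The $b_\ell$ are a basis for both $\Sk(\Sigma,\mu)$ and $\mathcal L$. So they are characterized by these properties.

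By Theorem~\ref{lusztig}(b), a flip of $\tau$ changes neither $\mathcal L$ nor the class of $\pm s_\ell$ modulo $q\mathcal L$. Any two triangulations are related by flips \cite{Hat}. So $\pm b_\ell$ does not depend on $\tau$, and naturality follows.

For (a), extend $T$ to a triangulation and use the characterization of the basis. For (b), triangulate the collapsed surface and insert a triangle with a side of weight zero; this identifies the vectors $s_\ell$. Part (c) follows from (a) and (b) by the argument in the second paragraph of the proof of Lemma~\ref{corner}.
\end{proof}

\section{Shortest arcs}\label{s6}

In this section, $\ell$ is a lamination on a marked surface $\Sigma$ which is neither a polygon nor the twice-punctured sphere. The function $\delta(x,y):=|d(x,y)|$ is a $\Gamma$-invariant integer-valued pseudometric on $X$.

We partition $X$ into {\em blocks}. A lift of a puncture is a block by itself, and the vertices along one lift of a boundary circle form a block. Blocks are proper intervals in the cyclic order, so each is linearly ordered. A {\em chord} $xy$ is a pair of distinct points of $X$. It is {\em essential} if its ends lie in different blocks. Let $L$ be the minimum of $\delta$ on essential chords, and $S$ be the set of essential chords attaining it. These need not project to simple arcs.

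\begin{lemma}\label{surgery}
Suppose that $x<x'<y<z$ and $xy,x'z\in S$. At least one of the two pairs of opposite sides of this quadrilateral consists of essential chords. If $xz$ and $x'y$ are essential then they belong to $S$, and $[x,x']$ and $[y,z]$ are unlinked.
\end{lemma}

\begin{proof}
If two adjacent sides were inessential then a diagonal would be too. If $xz$ and $x'y$ are essential then $0\leq|\Delta(x,x';y,z)|\leq2L-2L$ by Lemma~\ref{flat}(a).
\end{proof}

A block $A$ is {\em loose} if some vertex is joined by $S$ to infinitely many vertices of $A$.

\begin{lemma}\label{loose}
Let $A$ be an infinite block which meets a chord of $S$. Let $g$ be the generator of its stabilizer with $a<ga$ for $a\in A$.
\begin{enumerate}
\item If $A$ is loose then all intervals in $A$ are unlinked from all intervals in $X\setminus A$, and $d(x,ga)=d(x,a)$ for $a\in A$ and $x\notin A$. There is a $g$-invariant set $A_{\min}\subseteq A$ such that any vertex joined by $S$ to $A$ is joined to exactly the vertices of $A_{\min}$.
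\item If $A$ is not loose then the number of sides between two vertices of $A$ with a common neighbor in $S$ is bounded in terms of $L$ and $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that all of the intervals in (a) are unlinked. Then $d(x,a')-d(x,a)$ does not depend on $x\notin A$. Hence, $d(x,g^ja)$ is an affine function of $j\in\Z$. It is dominant, so it is constant. We get the conclusions of (a), with $A_{\min}$ the set where $\delta(x,\cdot)$ is minimal on $A$. In particular, $A$ is loose.

Otherwise, $X\setminus A$ is not a single puncture. So for $x\notin A$ the intervals $[g^{-j}x,g^{-j-1}x]$ cover it. The integers $u_j:=\delta(g^{j+1}a,x)-\delta(g^ja,x)$ satisfy
\[
u_{j+1}-u_j=|\Delta(a,ga;g^{-j}x,g^{-j-1}x)|\geq0,
\]
and they are not all equal. So $\delta(g^ja,x)$ grows with slope at least one in one of the two directions. By the triangle inequality and subadditivity, $\delta(a,g^ja)\geq|j|$ for all $j$. Vertices with a common neighbor in $S$ are at distance at most $2L$. This gives the bound in (b), and $A$ is not loose.
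\end{proof}

Next, we split off the loose blocks. Let $A$ be loose and $x\notin A$. By Lemmas~\ref{flat}(b) and \ref{loose}(a), the restriction of $\ell$ to $\{x\}\cup A$ is $g$-invariant, and it depends on $x$ only through the corner arcs at $x$. By Lemma~\ref{corner}(c), the most that can be removed at $x$ is $\gamma(x):=c(x;a,ga)$, for any $a\in A$. Removing $\gamma(x)$ gives a lamination on a once-punctured disc which does not depend on $x$. We call this the {\em collar} of $A$. The arc from $a$ to its puncture has weight
\[
\alpha_a:=d(a,x)-\gamma(x)^*.
\]
Lemma~\ref{flat}(c), applied to $a<ga<y<z$, gives $\alpha_a\preceq c(a;y,z)$ for all $y,z\notin A$.

Let $\Sigma^\bullet$ be obtained from $\Sigma$ by shrinking the loose boundary circles to punctures. Its set of vertices $X^\bullet$ is obtained by collapsing the loose blocks. Define a lamination $\ell^\bullet$ on it by representing a loose block by any of its vertices $a$, then removing corner arcs $\alpha_a$. This is independent of the representatives by Lemma~\ref{flat}(b). It also makes sense if $\Sigma^\bullet$ is the twice-punctured sphere, when it produces the dominant weight $\gamma(x)-\alpha_x$, with $\alpha_x:=0$ if $x$ is a puncture.

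Assume for the moment that $\Sigma^\bullet$ is not the twice-punctured sphere. The image $S^\bullet$ of $S$ still satisfies Lemma~\ref{surgery}, and it joins each vertex to only finitely many vertices in any one block. The next two lemmas use only these two properties and $\Gamma$-invariance.

A chord $ay\in S^\bullet$ {\em dominates} a chord $a'z\in S^\bullet$ if they cross and $a<a'$ lie in the same block. In that case, $az$ and $a'y$ belong to $S^\bullet$. Let $U$ be the set of undominated chords. A chord of $U$ is {\em uncrossed} if no chord of $U$ crosses it.

\begin{lemma}\label{ptolemy}
Every chord in $S^\bullet\setminus U$ is dominated by a chord of $U$. Two blocks joined by $S^\bullet$ are joined by $U$. If two chords of $U$ cross then their ends lie in four different blocks, and all four sides of the quadrilateral belong to $U$.
\end{lemma}

\begin{proof}
If a chord is dominated then one of its ends can be moved down within its block without leaving $S^\bullet$. Starting from $a_0y_0$, this process produces chords $a_jy_j$ such that $a_jy_0$ and $a_0y_j$ are in $S^\bullet$, by Lemma~\ref{surgery}. So it terminates. If $a_0y_0$ dominates a given chord then so does each $a_jy_j$. This proves the first two statements.

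Suppose that $x_1<x_2<x_3<x_4$ and $x_1x_3,x_2x_4\in U$. The four blocks are different, since neither chord dominates the other. So the four sides are in $S^\bullet$. By symmetry, it suffices to show that $x_1x_2\in U$. A chord dominating it at $x_1$ would dominate $x_1x_3$. So suppose that $ay$ dominates it, with $a<x_2$ in the block of $x_2$. If $y\in(x_2,x_4)$ then $ay$ dominates $x_2x_4$. Otherwise, $y\in[x_4,x_1)$ and $ay$ crosses $x_1x_3$. If $y$ is in the block of $x_1$ then $ay$ dominates $x_1x_3$. If it is not then $ax_3\in S^\bullet$ by Lemma~\ref{surgery}, and this dominates $x_2x_4$. Each case is a contradiction.
\end{proof}

A {\em clique} is a maximal set $K$ of at least four vertices, any two of which are joined by $U$. By Lemma~\ref{ptolemy}, every crossed chord of $U$ lies in a clique. The {\em flat cell} of $K$ is the quotient of its convex hull by its stabilizer.

\begin{lemma}\label{cliques}
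\begin{enumerate}
\item The interiors of the flat cells embed disjointly in $\Sigma^\bullet$. Each is a surface of finite type, bounded by closed geodesics and uncrossed chords. The vertices of $K$ give all of its spikes and some of its cusps.
\item Every chord in $S^\bullet\setminus U$ is dominated by an uncrossed chord of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $xy\in U$ crosses a chord $uv$ of $K$. For any $w\in K\setminus\{x,y\}$, one of $wu,wv$ crosses $xy$. So $x$ and $y$ are joined to $w$, and $x,y\in K$ by maximality. It follows that the boundary chords of $K$ are uncrossed, and that two cliques containing crossing chords are equal. If the interiors of two hulls meet then the cliques do contain crossing chords, since each has at least four vertices. This gives the embedding.

A flat cell therefore has finite area and geodesic boundary. Doubling it, we see that it has finite type, and that each boundary geodesic is closed or runs between two spikes. The tip of a spike is isolated in the closure of $K$, so it belongs to $K$. A ray towards a point of $K$ leaves every compact set, so it ends in a spike or a cusp. This proves (a).

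For (b), let $ay\in U$ dominate $a'z$, with $a<a'$ in one block. If $ay$ is crossed then it lies in a clique $K$. No other point of $K$ is in the block of $a$. So the hull has a boundary geodesic leaving $a$ on the side of $a'$. By (a), this is an uncrossed chord $ay'$, and $a<a'<y'\leq y<z$.
\end{proof}

By Lemmas~\ref{surgery} and \ref{flat}(d), the restriction of $\ell^\bullet$ to a clique $K$ consists of corner arcs $\beta_u$ at the vertices $u\in K$, and nothing else.

Inside each flat cell, draw a simple closed curve next to each closed boundary geodesic, and one around each cusp that does not come from $K$. These curves are the {\em holes}. Cut $\Sigma^\bullet$ along the holes and the uncrossed chords. Discard the truncated flat cells, and shrink the holes in the other components to punctures. The resulting marked surfaces are the {\em pieces}.

Each piece inherits a lamination. A puncture which comes from a hole of $K$ is represented by any $u\in K$, with the corner arcs $\beta_u$ removed. To see that this makes sense, note that $K$ accumulates from both directions on the interval of vertices lying beyond the hole. So, given $u,u'\in K$, that interval is contained in an interval with ends in $K$ which is disjoint from $[u,u']$, hence, unlinked from it. Lemma~\ref{corner}(c) shows that $\beta_u$ can be removed, and Lemma~\ref{flat}(b) shows that the choice of $u$ does not matter.

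Everything so far is canonical. The {\em frame} of $\ell$ consists of its loose blocks, the sets $A_{\min}$, and the set $U$. To compute leading terms, we need a system of arcs $T$, which involves choices.
\begin{itemize}
\item Start with the uncrossed chords. Add arcs with ends in the cliques which cut each flat cell into triangles and monogons, each monogon containing one hole. Call the result $T^\bullet$. If $\Sigma^\bullet$ is the twice-punctured sphere, let $U$ and $T^\bullet$ be its unique arc.
\item Restore the loose boundary circles one at a time. Choose an arc ending at the corresponding puncture, which exists by Lemma~\ref{ptolemy}. Thicken it into a fan of arcs which end at the successive vertices of $A_{\min}$ from some $a$ to $ga$. All other arcs at the puncture now end at the image of $a$.
\end{itemize}
We call such a $T$ a {\em cutting system}. The possible cutting systems depend only on the frame. The set $\widetilde T$ of lifts of arcs of $T$ is a non-empty subset of $S$.

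A component $Y$ of $\Sigma\setminus T$ is a polygon in a fan, a triangle in a flat cell, or a piece with a monogon attached along each hole. In the last case, the lifts of the boundary circles formed by the monogons will be called {\em null lines}. Along a null line, $\ell|Y$ consists of corner arcs only, so its reduced lamination has weight zero there.

\begin{lemma}\label{persist}
Let $T$ be a cutting system for $\ell$. Suppose that $\ell'$ has the same weights as $\ell$ on the sides and on $T$, and that $c_{\ell|Y}\preceq c_{\ell'|Y}$ for every component $Y$ of $\Sigma\setminus T$. Then $\ell$ and $\ell'$ have the same weight on every chord of $S$.
\end{lemma}

\begin{proof}
Write $d'$ and $c'$ for the data of $\ell'$. Call a set $G\subseteq S$ {\em good} if $d'=d$ on $G$, and $c(x;y,z)\preceq c'(x;y,z)$ for all distinct $xy,xz\in G$.

\vspace{1mm}\noindent
{\bf Step 1.} {\em The set $S^+$ of chords in $S$ which cross no chord of $\widetilde T$ is good.}

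No diagonal of a polygon in a fan belongs to $S$. So a chord in $S^+\setminus\widetilde T$ gives a chord of $S^\bullet$ inside a component of the complement of the lifts of $T^\bullet$. This is in $U$ by Lemma~\ref{cliques}(b). It is not one of the uncrossed chords, so it lies in a clique. Hence, the original chord joins two vertices of a null line.

After the corner arcs $c_{\ell|Y}$ are removed, both $\ell|Y$ and $\ell'|Y$ have weight zero along a null line. So $\ell$ and $\ell'$ agree on all polygons with vertices on this line. Any angle between two chords of $S^+$ is divided by $\widetilde T$ into finitely many angles. Each of these is a corner of some $Y$, or has its three vertices on a null line. Now apply Lemma~\ref{corner}(c).

\vspace{1mm}
Take a chord of $S$ outside $S^+$. Let $F$ be the finite set consisting of its ends and the ends of the chords of $\widetilde T$ that cross it. Let $S_F$ consist of the chords of $S$ with ends in $F$. Extend the chords of $\widetilde T$ just mentioned to a maximal non-crossing subset $G$ of $S_F$. Any other chord of $\widetilde T$ has all of $F$ weakly on one side. So $G\subseteq S^+$, and $G$ is good. It suffices to prove the following claim.

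\vspace{1mm}\noindent
{\bf Claim.} {\em Let $G$ be a good maximal non-crossing subset of $S_F$, and $e\in S_F$. There is another such subset of the same size which contains $e$ and all chords of $G$ that do not cross $e$.}

\vspace{1mm}\noindent
We use induction on the number $N$ of chords in $G$ that cross $e$. The case $N=0$ is trivial.

\vspace{1mm}\noindent
{\bf Step 2.} {\em The case $N=1$.}

Let $f\in G$ cross $e$. Label the ends $x<x'<y<z$ so that $xz$ and $x'y$ are essential. These two chords are in $S$ and cross nothing in $G$, so they belong to $G$. Suppose that $f=xy$ and $e=x'z$. The other case is the mirror image, and uses the second criterion in Lemma~\ref{flat}(c).

The intervals $[x,x']$ and $[y,z]$ are unlinked for $\ell$. Since $G$ is good, the first criterion in Lemma~\ref{flat}(c) shows that they are unlinked for $\ell'$ too. Hence, $d'(x',z)=d(x',z)$.

Let $G'$ be obtained from $G$ by replacing $f$ with $e$. We check the angles between $e$ and another chord $x'w\in G'$. If $w=y$ then Lemma~\ref{flat}(b) gives
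\[
c(x';y,z)=c(x;y,z)+d(x',y)-d(x,y).
\]
The same holds for $\ell'$, so the required inequality follows from the one at $x$. If $w\in(x',y)$, we split the angle at $y$ and use Lemma~\ref{corner}(c). Otherwise, $w\in[x,x')$, since $x'w$ does not cross $f$. Then $c(x';z,w)=c(x';y,w)$ by Lemma~\ref{flat}(b), and again the same holds for $\ell'$. The angles at $z$ are treated in the same way. So $G'$ is good.

Finally, $G'$ is maximal. A chord $uv\notin G'$ of $S_F$ crossing nothing in $G'$ must cross $f$, so we may assume that $u\in(x,x']$ and $v\in(y,z]$. Then $xv$ and $uy$ are essential, so they belong to $G$ as above. Since $uv\neq e$, one of them crosses $e$, contradicting $N=1$.

\vspace{1mm}\noindent
{\bf Step 3.} {\em The case $N\geq2$.}

Let $e=xy$, and list the chords of $G$ crossing it as $f_i=u_iv_i$, where
\[
x<u_1\leq\cdots\leq u_N<y<v_N\leq\cdots\leq v_1.
\]
By symmetry, we may assume that $u_1\neq u_N$. We look for a chord $e'\in S_F\setminus G$ joining an end of $e$ to an end of some $f_i$.

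If $v_1\neq v_N$ then one of $xu_N,xv_N$ will do, by Lemma~\ref{surgery}. So suppose that $v_1=v_N=v$, and write $\sim$ for lying in the same block. We can take $xu_N$ unless $x\sim u_N$ or $y\sim v$. We can take $u_1y$ unless $u_1\sim y$ or $x\sim v$. Note that $x\sim u_N$ implies $x\sim u_1$. So if both choices fail then one of $e,f_1,f_N$ is inessential, which is false.

The chord $e'$ does not cross $e$. It crosses fewer than $N$ chords of $G$, all of which are among the $f_i$. Applying the claim to $e'$ gives a set in which fewer than $N$ chords cross $e$. Now apply the claim to $e$.
\end{proof}

\begin{lemma}\label{acc}
Let $\ell_1,\ell_2,\dots$ be laminations with the same side weights and the same $L$, whose sets of shortest chords satisfy $S_1\subseteq S_2\subseteq\cdots$. Then their frames are eventually constant.
\end{lemma}

\begin{proof}
The set of loose blocks and the sets $A_{\min}$ increase, and they are finite modulo $\Gamma$. So we may assume that they are constant, and that $\Sigma^\bullet$ is not the twice-punctured sphere.

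The union $S_\infty^\bullet$ of the $S_j^\bullet$ is closed under the surgery of Lemma~\ref{surgery}. By the uniform bound in Lemma~\ref{loose}(b), it joins each vertex to only finitely many vertices in any block. So Lemmas~\ref{ptolemy} and \ref{cliques} apply to its set $U_\infty$ of undominated chords. The uncrossed chords of $U_\infty$ form finitely many orbits, so they lie in $S_j^\bullet$ for large $j$. By Lemma~\ref{cliques}(b), we then have $U_j=U_\infty\cap S_j^\bullet$. Thus, the $U_j$ eventually increase.

The flat cells of $U_j$ therefore increase too. Their total area is a bounded multiple of $\pi$, so their union stabilizes. After that, they can change only by erasing some of their finitely many boundary geodesics. Each has finitely many spikes and cusps, so the cliques stabilize. The remaining chords of $U_j$ are uncrossed, so they form a bounded number of orbits.
\end{proof}

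\section{The web basis}\label{s7}

We now define a web $W_\ell$ for each lamination $\ell$ on each marked surface $\Sigma$, by induction on the rank of $\Gamma$. Use the first of the following rules which applies.
\begin{enumerate}[label=(\arabic*)]
\item If $\Sigma$ is the twice-punctured sphere then $W_\ell$ consists of concentric circles, labelled by the standard word of the weight $\ell$.
\item If $\ell$ is not reduced, add the corner arcs $c_\ell$ to the web of its reduced lamination. Do this at all vertices at once, and then sort each side once.
\item If $\Sigma$ is a polygon then $W_\ell$ is the web $W_b$ from Theorem~\ref{disc}, where $b\in B$ represents $\ell$.
\item If some boundary circles have weight zero, replace them by punctures and use the web of the resulting lamination.
\item Otherwise, decompose $\Sigma$ as in $\S$\ref{s6}.
\begin{itemize}
\item In each piece, draw the web of its lamination.
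\item In each flat cell, draw corner arcs $\beta_u$ at the spikes and concentric circles $\beta_u$ around the cusps which come from the clique. Sort the words on its sides.
\item If $\Sigma^\bullet$ is the twice-punctured sphere, use $W_{\ell^\bullet}$ instead of the previous two items.
\item Cut each collar into polygons along the arcs from its puncture to $A_{\min}$, and draw the webs of these polygons. Attach the collar to $\Sigma^\bullet$ along a small circle around the puncture.
\end{itemize}
\end{enumerate}
The induction is legitimate. A piece has the same fundamental group as a component of $\Sigma\setminus T$, and cutting along an essential arc lowers the rank for every component.

Write $\ell\to\ell'$ if $\ell'\neq\ell$ and $b_{\ell'}$ occurs in $W_\ell\in\Sk(\Sigma,\mu)$.

\begin{theorem}\label{main}
\begin{enumerate}
\item For any orientation-preserving homeomorphism $\phi$ of marked surfaces, we have $\phi(W_\ell)\doteq W_{\phi\ell}$ modulo isotopy and local relations.
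\item The coefficient of $b_\ell$ in $W_\ell$ is $\pm1$.
\item If $\ell\to\ell'$ then $c_\ell\preceq c_{\ell'}$.
\item There is no infinite sequence $\ell_1\to\ell_2\to\cdots$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (c) is immediate from rule (2) and Theorem~\ref{canonical}(c). We prove the rest by induction on the rank of $\Gamma$.

For (a), the order of concentric circles is immaterial, since the braiding gives an isomorphism between any two orderings of a word which can be slid around the annulus. This deals with (1). Rule (3) is covered by Theorem~\ref{disc}. The other rules involve no choices, because sorting webs depend only on the word. In (5), we first isotope $\phi$ so that it matches the uncrossed chords, the holes and the collars for $\ell$ with those for $\phi\ell$. Then we apply the induction hypothesis.

For the twice-punctured sphere, (b) and (d) follow from Theorem~\ref{canonical}(a). By Theorem~\ref{canonical}(b) and (c), rules (2) and (4) preserve (b). In an infinite sequence as in (d), the corner weights increase and are bounded by the side weights. So they are eventually constant. We may therefore assume that all of the $\ell_j$ are reduced. If $\Sigma$ is a polygon, (b) and (d) now follow from Theorem~\ref{disc}. Otherwise, we replace the boundary circles of weight zero by punctures. It remains to consider rule (5).

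Let $T$ be any cutting system for $\ell$, and $\nu$ be the weights of $\ell$ on $T$. We examine $W_\ell$ in each component $Y$ of $\Sigma\setminus T$.
\begin{itemize}
\item In a polygon of a fan, we see the web of a polygon of the collar. The other strings which crossed the thickened arc appear as corner arcs at the apex. Their total weight is $\gamma(x)$, where $x$ is the apex.
\item In a triangle of a flat cell, we see the corner arcs $\beta_u$.
\item In a piece with monogons attached, we see the web of the piece, and the corner arcs $\beta_u$ in each monogon.
\end{itemize}
In the last two cases, the strings of a collar contribute further corner arcs $\alpha_a$ at each vertex $a$ on a loose circle. In every case, these are exactly the corner arcs that were removed from $\ell|Y$ in $\S$\ref{s6}. So $W_\ell\in\Sk_{\leq\nu}$, and rules (2) and (4) show that
\begin{equation}\label{leading}
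W_\ell\doteq\bigotimes_YW_{\ell|Y}\qquad\text{in }\Sk_{\leq\nu}/\Sk_{<\nu}.
\end{equation}
Together with Theorem~\ref{canonical}(a), this proves (b).

Suppose that $\ell\to\ell'$, and let $L'$ and $S'$ be the data of $\ell'$. The weights of $\ell'$ on $T$ are at most $\nu$, and the arcs of $T$ are essential. So $L'\leq L$. If $L'=L$ then these weights are equal to $\nu$. In that case, \eqref{leading} shows that
\begin{equation}\label{step}
\ell|Y=\ell'|Y\ \text{ or }\ \ell|Y\to\ell'|Y\quad\text{for each $Y$, with an arrow for at least one $Y$.}
\end{equation}
By (c), the hypotheses of Lemma~\ref{persist} hold. Hence, $S\subseteq S'$.

In an infinite sequence $\ell_1\to\ell_2\to\cdots$, the number $L$ is therefore eventually constant, and from then on the sets $S_j$ increase. By Lemma~\ref{acc}, the frame is eventually constant. So one $T$ is a cutting system for all of the later $\ell_j$. By \eqref{step}, there is an infinite sequence of arrows for some component of $\Sigma\setminus T$. This contradicts the induction hypothesis, and proves (d).
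\end{proof}

\vspace{2mm}\noindent
{\em Proofs of the results in the introduction.}
The once-punctured sphere has the empty web as a basis. Any other punctured surface is a marked surface without sides, so the module of $\S$\ref{s4} is $\Sk_n(\Sigma)$. Let $\ell'\lhd\ell$ mean that there is a non-empty path from $\ell$ to $\ell'$. Each $\ell$ is the source of finitely many arrows. So Theorem~\ref{main}(d) and K\"onig's lemma show that $\unlhd$ is a partial order in which each element has finitely many predecessors. It is invariant by Theorems~\ref{canonical} and \ref{main}(a). By Theorem~\ref{main}(b), the transition matrix between the $W_\ell$ and the $b_\ell$ is triangular with diagonal entries $\pm1$. So it is invertible over $\A$. This proves Theorems~\ref{th1} and \ref{th2}.

The modules $M(\lambda)$ are free, and at $q=1$ they specialize to the spaces of $SL_n$-invariants. So $\C\otimes_\A\Sk_n(\Sigma)$ is the skein module of classical webs. Evaluating a web on a flat connection identifies this with $\C[\Hom(\pi_1\Sigma,SL_n)]^{SL_n}$, by the Peter--Weyl theorem; see also \cite{Sik1}. Theorem~\ref{th3} follows.

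\vspace{4mm}
\begin{center}{\sc Appendix: Relations}\end{center}
\vspace{2mm}

We complete the proof of Lemma~\ref{core} by showing that two bridges for $f$ give the same vector \eqref{zf}, up to sign. By induction, $Z_{f'}$ is well defined for all bounded $f'>f$.

If only two positions modulo $m$ are non-trivial then the weight space has rank one, and both vectors are $\pm b\cdot f$. If the two bridges have no position in common modulo $m$ then each remains a bridge after the other is used, and the rungs commute.

So we may assume that the bridges are $i<j$ and $j<l$, with $l<i+m$. Erase the trivial strings of $b\cdot f$, and rotate so that the strings in positions $i,j,l$ are the first three. Let
\[
a:=\tfrac nm(f(j)-f(i)),\qquad a':=\tfrac nm(f(l)-f(j)).
\]
Either $f(i)=j$ or $f(i)\geq l$. Either $f(l)=j+m$ or $f(l)\leq i+m$. The two equalities cannot both hold, because $l\neq i+m$. In each of the three remaining cases, the two bridges extend to sequences of bridges ending at the same permutation, and we need one identity between the corresponding products of rungs.

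\vspace{2mm}\noindent
{\bf Case 1:} $f(i)\geq l$ and $f(l)\leq i+m$. The three values can be reversed in either of the two usual ways. The identity is
\[
F_1^{(a)}F_2^{(a+a')}F_1^{(a')}=F_2^{(a')}F_1^{(a+a')}F_2^{(a)},
\]
which is the quantum Verma identity \cite[$\S$39.3]{Lus}.

\vspace{2mm}\noindent
{\bf Case 2:} $f(i)=j$. The bridge $i<j$ makes the middle string trivial, after which $i<l$ is a bridge. Both sequences end with the values in the order $f(l),f(i),f(j)$. We need
\[
F_1^{(a)}F_{13}^{(a')}\doteq F_2^{(a')}F_1^{(a+a')}
\]
on vectors whose middle string has thickness $0$. This is coassociativity of splits.

\vspace{2mm}\noindent
{\bf Case 3:} $f(l)=j+m$. Now the bridge $j<l$ makes the middle string trivial, and both sequences end with the order $f(j),f(l),f(i)$. We need
\[
F_2^{(a')}F_{13}^{(a)}\doteq F_1^{(a)}F_2^{(a+a')}
\]
on vectors whose middle string has thickness $n$. Let $c:=n-a-a'$. By associativity, it suffices to compare two maps $\ext^aV\to\ext^{a+c}V\otimes\ext^{a+a'}V$. One creates a cup of thicknesses $(a+c,a')$ on the left of the input and merges the input with $a'$. The other creates a cup of thicknesses $(c,a+a')$ on the right and merges the input with $c$. By \eqref{ms}, up to an overall sign, each sends $v_S$ to
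\[
q^{-a'c}\sum(-q)^{\inv(P,T)}v_{S\cup P}\otimes v_{S\cup T},
\]
summing over the partitions $\{1,\dots,n\}=S\sqcup P\sqcup T$ with $|P|=c$.

\end{document}
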